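\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,boxedminipage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\MUG}{\mathsf{Min}\textrm{-}\mathsf{UG}}
\newcommand{\VUG}{\mathsf{Vertex}\textrm{-}\mathsf{UG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\newcommand{\ee}{\varepsilon}
\newcommand{\Jc}{\mathcal J}

\title{Approximating Unique Games and Odd Cycle Transversal\\ in Minor Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of making a Unique Games instance satisfiable by deleting constraints, or more generally variables, of minimum total weight, when the constraint graph is $K_r$-minor free. We give a polynomial time $O(\log r)$-approximation algorithm for arbitrary permutation constraints and arbitrary alphabet size $k$. In particular, when a $1-\ee$ fraction of the constraints can be satisfied, it satisfies a $1-O(\ee\log r)$ fraction, where the previous guarantee was $1-O(\sqrt{r\ee})$. For fixed $r$, we also give a $(1+\eta)$-approximation algorithm for variable deletion that runs in time $n^{O(\eta^{-1}\log k)}$. For $k=2$, this is a polynomial time approximation scheme for vertex weighted {\sf Odd Cycle Transversal} in every proper minor closed class. The best published ratio that we know for this problem is $2.4$, and it requires planarity.

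The first algorithm combines low diameter graph decomposition with conditioning in a linear program. The second is based on a separator theorem: the labels on a balanced vertex separator can be predicted from $O(m)$ labels, at the price of an $O(1/m)$ fraction of the objective. This reduces the problem to instances of treewidth $O(\log n)$.
\end{abstract}

\section{Introduction}

An instance of Unique Games with alphabet size $k\ge2$ consists of an $n$-vertex graph $G=(V,E)$ and a permutation $\pi_{uv}=\pi_{vu}^{-1}$ of $[k]$ for each edge $uv$. An assignment $x:V\to[k]$ satisfies the edge $uv$ if $x(v)=\pi_{uv}(x(u))$. We consider two ways of paying for an unsatisfiable instance.

In the $\MUG_k$ problem the edges have costs, and we minimize the cost of the unsatisfied edges. In the $\VUG_k$ problem the vertices have weights $w_v>0$. A labeling $x:V\to[k]\cup\{\bot\}$ \emph{deletes} the vertices labeled $\bot$, and it is \emph{valid} if it satisfies every edge with no deleted endpoint. We minimize
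\[
w(x)=\sum_{v:\,x(v)=\bot}w_v
\]
over valid labelings. This version is also known as Strong Unique Games~\cite{KR,GL}. When $k=2$ and every $\pi_{uv}$ swaps the two labels, the two problems are {\sf Min-UnCut} and {\sf Odd Cycle Transversal}.

The vertex problem is the more general one. Given an instance of $\MUG_k$, subdivide each edge $uv$ by a vertex whose weight is the cost of $uv$, and put the identity and $\pi_{uv}$ on the two halves. Give each original vertex its weighted degree as its weight. An assignment yields a valid labeling of the same cost. Conversely, a valid labeling yields an assignment of no larger cost, by labeling the deleted vertices arbitrarily. Subdivision preserves being $K_r$-minor free for $r\ge4$, which we assume throughout.

Khot's Unique Games Conjecture~\cite{Khot} says that almost satisfiable instances are hard to distinguish from almost unsatisfiable ones. Recent preprints announce a proof of it~\cite{OAI1}, and a proof that {\sf Min-UnCut} is $\mathbf{NP}$-hard to approximate within any constant~\cite{OAI2}. We do not use these results, but they indicate that constant approximation ratios require structure in the constraint graph. In general graphs, $\MUG_k$ can be approximated within $O(\log n)$~\cite{GT} and within $O(\sqrt{\log n\log k})$~\cite{CMM}.

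Alev and Lau~\cite{AL} studied $K_r$-minor free constraint graphs. These have many small Laplacian eigenvalues, which makes them bad inputs for spectral methods. Suppose that the optimum violates an $\ee$ fraction of the constraints. For constraints of the form $x_u-x_v\equiv c_{uv}\pmod k$, their algorithm violates an $O(r\ee)$ fraction. For general permutations it violates an $O(r\sqrt\ee)$ fraction, which Filtser~\cite{Filtser} improved to $O(\sqrt{r\ee})$. This leaves two questions. Is the square root needed for general permutations? And how small can the approximation ratio be made once $r$ is fixed?

\subsection{Our Results}

Our first theorem removes the square root, and it applies to vertex deletion as well.

\begin{theorem}\label{thm:const}
There is a randomized algorithm for $\VUG_k$ in $K_r$-minor free graphs that outputs a valid labeling of expected cost $O(\log r)\cdot\OPT$. The hidden constant is absolute, and the expected running time is polynomial in the input length.
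\end{theorem}

By the reduction above, the same ratio holds for $\MUG_k$. Graphs of genus $g$ exclude a clique minor of order $O(\sqrt g)$, so we obtain the following.

\begin{corollary}
Given a Unique Games instance in which a $1-\ee$ fraction of the constraints can be satisfied, one can satisfy an expected $1-O(\ee\log r)$ fraction in polynomial time if the graph is $K_r$-minor free, and an expected $1-O(\ee\log g)$ fraction if it has genus $g\ge2$.
\end{corollary}

Our second theorem shows that, for fixed $r$ and $k$, the ratio can be brought arbitrarily close to one.

\begin{theorem}\label{thm:ptas}
Fix $r$. For every $\eta\in(0,1/2]$, there is an algorithm for $\VUG_k$ in $K_r$-minor free graphs that outputs a valid labeling of cost at most $(1+\eta)\cdot\OPT$. Its expected running time is $n^{O(\eta^{-1}\log k)}$ times a polynomial in the input length.
\end{theorem}

\begin{corollary}
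Vertex weighted {\sf Odd Cycle Transversal} has a polynomial time approximation scheme in $K_r$-minor free graphs for every fixed $r$.
\end{corollary}

For alphabets of polynomial size, Theorem~\ref{thm:ptas} gives only a quasi-polynomial time scheme. We were not able to obtain a polynomial time scheme for unbounded alphabets. The overviews of the two proofs are in Section~\ref{sec:over1} and Section~\ref{sec:over2}.

\subsection{Related Work}

Baker's technique~\cite{Baker} gives approximation schemes for the maximization versions of these problems. As pointed out in~\cite{AL}, it does not apply to minimization, because the weight that it discards may be much larger than the optimum. For weighted {\sf Odd Cycle Transversal} in planar graphs, Goemans and Williamson~\cite{GW} gave a primal-dual constant factor algorithm, and Berman and Yaroslavtsev~\cite{BY} obtained the ratio $2.4$. Ghoshal and Louis~\cite{GL} gave algorithms for Strong Unique Games in general graphs, with guarantees that depend polynomially on $k$. Taking $r=n+1$ in Theorem~\ref{thm:const} gives the ratio $O(\log n)$ for every $k$.

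The rounding in Theorem~\ref{thm:const} uses conditioning on one vertex, as in propagation rounding~\cite{AKKSTV,BRS}. It repeats a partial rounding until all vertices are covered, as in~\cite{KT,CMM}. The factor $\log r$ comes from the decompositions of Conroy and Filtser~\cite{CF}.

The work closest to Theorem~\ref{thm:ptas} is that of Cohen-Addad, Le, Pilipczuk and Pilipczuk~\cite{CLPP}. They embed minor free metrics into graphs of polylogarithmic treewidth with expected distortion $1+\eta$. For planar graphs, the treewidth was later reduced to $O(\eta^{-1}\log^3n)$~\cite{CCCLPP}. Our construction is an analogue for vertex deletions and permutation constraints, and its width is $O(\eta^{-1}\log n)$, which is what makes the running time polynomial.

We use several other known ideas. Passing from a statement about lengths to a statement about cuts by multiplicative weights is due to R\"acke~\cite{Racke}. Portals come from Arora~\cite{Arora}, and balancing the boundary during a recursive dissection comes from Frederickson~\cite{Fred}. Lemma~\ref{lem:clusters} adapts the Whitney-type partitions of Lee and Naor~\cite{LN} and the connected zero-extensions of Englert et al.~\cite{EGKRTT}.

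\subsection{Organization}

Section~\ref{sec:decomp} states the facts about minor free graphs that we need. Section~\ref{sec:const} proves Theorem~\ref{thm:const}. Section~\ref{sec:ptas} derives Theorem~\ref{thm:ptas} from a lemma about splitting an instance, which is proved in Section~\ref{sec:split}.

\section{Low Diameter Graph Decompositions}\label{sec:decomp}

In a graph with edge lengths, $d$ is the shortest path distance and $B(v,R)$ is the closed ball of radius $R$ around $v$. The diameter of a set is always measured in $d$. We write $N[A]$ for the set $A$ together with its neighbors, and $c(A)=\sum_{v\in A}c_v$ for vertex weights $c$. For a path $W$, we let $\pi_W$ be the composition of the permutations along $W$, and we set $\pi_W(\bot)=\bot$.

The next two theorems are due to Conroy and Filtser. In both, $G$ is a $K_r$-minor free graph with edge lengths and $\Delta>0$.

\begin{theorem}[\cite{CF}]\label{thm:padded}
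One can sample in expected polynomial time a partition of $V$ into sets of diameter at most $\Delta$, such that each ball $B(v,R)$ fails to be contained in a single set with probability at most $O(\log r)\cdot R/\Delta$.
\end{theorem}

\begin{theorem}[\cite{CF}]\label{thm:cover}
One can construct in expected polynomial time $s=O(r^4)$ partitions of $V$ into sets of diameter at most $\Delta$, such that each ball of radius $\Delta/9$ is contained in a set of one of the partitions.
\end{theorem}

We also use the linear grid theorem of Demaine and Hajiaghayi.

\begin{theorem}[\cite{DH}]\label{thm:grid}
A $K_r$-minor free graph of treewidth $\tau$ has a square grid minor of side $\Omega_r(\tau)$. Consequently, a $K_r$-minor free graph with a vertex cover of size $q$ has treewidth $O_r(\sqrt q)$.
\end{theorem}

Finally, $K_r$-minor free graphs have bounded average degree~\cite{Mader}. So there is a $\kappa_0=\kappa_0(r)$ such that each of them has an orientation with outdegrees at most $\kappa_0$. Put $\kappa=\kappa_0+2$.

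\begin{lemma}\label{lem:density}
Let $G$ be $K_r$-minor free, with vertex weights $c_v\in[0,1]$. A family of disjoint connected sets $A$, each with $c(N[A])\ge\kappa$, has at most $\kappa\cdot c(V)$ members.
\end{lemma}
\begin{proof}
At most $c(V)$ members have $c(A)\ge1$. Contract every other member $A$ to a vertex of weight $c(A)$, and orient the resulting minor with outdegrees at most $\kappa_0$. All weights are still at most one. A contracted vertex and its out-neighbors weigh at most $\kappa_0+1$, so its in-neighbors weigh at least one. Each vertex is an in-neighbor of at most $\kappa_0$ vertices. Hence there are at most $\kappa_0\,c(V)$ contracted vertices.
\end{proof}

\section{General Alphabets}\label{sec:const}

\subsection{Linear Programming Relaxation}

We use three levels of the Sherali-Adams hierarchy. For each $U\subseteq V$ with $|U|\le3$, the variables describe a probability distribution $\mathcal D_U$ on the valid labelings of $G[U]$. The constraints say that $\mathcal D_{U'}$ is the marginal of $\mathcal D_U$ whenever $U'\subseteq U$. The objective is to minimize
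\[
\sum_{v\in V}w_v\ell_v,\qquad\text{where }\ell_v=\Pp[x(v)=\bot].
\]
This linear program has $O(n^3k^3)$ variables, and its value is at most $\OPT$. Probabilities of events about $x$ on at most three vertices always refer to the distributions $\mathcal D_U$.

\subsection{Proof Overview}\label{sec:over1}

The algorithm in~\cite{AL} cuts the graph into clusters of diameter $\Delta$ and propagates labels along a tree in each cluster. An edge inside a cluster is then violated with probability $O(\Delta)$, however short it is. Balancing this against the cost $O_r(\ee/\Delta)$ of the decomposition produces the square root.

We keep $\Delta$ constant. We condition on the label of one vertex in each cluster, and we label only the vertices whose conditional distribution is concentrated. The remaining vertices are left open. Separating the labeled vertices from the open ones costs only a constant times the LP value. Each vertex is open with probability at most $1/2$, so we can repeat with fresh randomness and pay a geometric series.

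\subsection{Rounding Algorithm}

\noindent\begin{boxedminipage}{\textwidth}
\begin{algo}[Rounding]\label{alg:round}
Give each edge $uv$ the length $\max\{\ell_u,\ell_v\}$. Run independent copies of the following round, always on the whole graph. The final value of a vertex is its outcome in the first round that does not leave it open.
\begin{enumerate}
\item Sample a partition from Theorem~\ref{thm:padded} with $\Delta=1/4$. Delete each vertex $v$ for which $B(v,\ell_v)$ is not contained in the cluster of $v$.
\item In each cluster pick a vertex $z$. Sample $a$ from $\mathcal D_{\{z\}}$, and sample $\theta$ uniformly from $[1/2,1]$.
\item For each vertex $v$ of this cluster that was not deleted, let
\[
p_v(b)=\Pp[x(v)=b\mid x(z)=a],\qquad q_v=\Pp[x(v)=\bot\mid x(z)=a],\qquad p^*_v=\max_{b\in[k]}p_v(b).
\]
If $p_v^*>\theta$, give $v$ the label attaining the maximum. If $p_v^*\le\theta<p_v^*+q_v$, delete $v$. Otherwise leave $v$ open.
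\end{enumerate}
\end{algo}
\end{boxedminipage}

\subsection{Main Lemma}

\begin{lemma}\label{lem:round}
A single round has the following properties.
\begin{enumerate}
\item If $u$ gets the label $b\in[k]$, then every neighbor $v$ is deleted or gets the label $\pi_{uv}(b)$.
\item A vertex $v$ is deleted with probability $O(\log r)\cdot\ell_v$.
\item A vertex $v$ is left open with probability at most $1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first property, suppose that $v$ is not deleted. The edge $uv$ has length $\ell_u$ or $\ell_v$, and both endpoints survived step 1, so they are in the same cluster. Let $b'=\pi_{uv}(b)$. Under $\mathcal D_{\{z,u,v\}}$, the event $x(u)=b$ forces $x(v)\in\{b',\bot\}$. Hence
\[
p_v(b')+q_v\ge p_u(b)>\theta .
\]
So $v$ is not open, and it gets a label $b''$ with $p_v(b'')>\theta$. If $b''\ne b'$, then $p_v(b'')+p_v(b')+q_v>2\theta\ge1$, which is impossible.

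For the second property, step 1 deletes $v$ with probability $O(\log r)\ell_v$ by Theorem~\ref{thm:padded}. Given the partition, step 3 deletes $v$ with probability at most $2\,\Exp[q_v]=2\ell_v$.

For the third property, we claim that every path $W$ from $z$ to $v$ satisfies
\[
\Pp\big[x(v)\notin\{\bot,\pi_W(x(z))\}\big]\le\sum_{y\in W,\ y\ne v}\ell_y .
\]
This is clear when $v=z$. Otherwise let $u$ precede $v$ on $W$, and consider $\mathcal D_{\{z,u,v\}}$. If the bad event occurs for $v$, then either it occurs for $u$ or $x(u)=\bot$. The claim follows by induction. For a shortest path, the right side is at most $d(z,v)\le1/4$. Therefore $\Exp[p_v^*+q_v]\ge3/4$, and $v$ is left open with probability at most $2\,\Exp[1-p_v^*-q_v]\le1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:const}}

Consider an edge $uv$ whose endpoints both end with labels in $[k]$, and suppose that $u$ receives its final value no later than $v$. By the first property, $v$ is not open in the round that decides $u$. So $v$ is decided in that same round, and the edge is satisfied. Thus the output is valid.

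The rounds are independent. By the second and third properties, $v$ is finally deleted with probability at most $\sum_{i\ge0}2^{-i}\cdot O(\log r)\ell_v$. So the expected cost is $O(\log r)$ times the LP value. The expected number of rounds is $O(\log n)$. \qed

\section{An Approximation Scheme}\label{sec:ptas}

From now on $r$ is fixed, and the constants in $O(\cdot)$ depend only on $r$.

\subsection{Problem Formulation}

We replace the given instance by one in which a vertex may have several copies. The copies are kept consistent through auxiliary variables.

\begin{definition}[Split instance]
A \emph{split instance} $\Jc$ has two kinds of variables, all with values in $[k]\cup\{\bot\}$. The first kind are \emph{copies} of the vertices of $G$, at least one for each vertex. The second kind are \emph{portals}, and each portal $p$ is associated with a vertex $z(p)$.

A copy of $v$ may have \emph{links}. A link is a pair $(p,W)$, where $W$ is a path in $G$ from $z(p)$ to $v$. It requires the value of the copy to be either $\bot$ or the image under $\pi_W$ of the value of $p$. We require two properties.
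\begin{enumerate}
\item For each edge $uv$ of $G$, some copy of $u$ and some copy of $v$ are constrained to satisfy $\pi_{uv}$ unless one of them is $\bot$.
\item The copies of each vertex form a connected graph when we join copies that have a common link.
\end{enumerate}
A solution pays $w_v$ for each copy of $v$ with value $\bot$.
\end{definition}

The \emph{load} of $\Jc$ is the following vector $w'\ge w$. Each copy of $v$ contributes $w_v$ to $w'_v$. For each of its links $(p,W)$, it also contributes $w_v$ to $w'_y$ for every vertex $y$ of $W$. We write $w'(x)$ for the total load of the vertices deleted by $x$.

\begin{lemma}\label{lem:load}
From an optimal solution of $\Jc$, one can obtain a valid labeling $\hat x$ of $G$ such that $w(\hat x)\le w'(x)$ for every valid labeling $x$.
\end{lemma}
\begin{proof}
Let $\hat x$ delete $v$ if some copy of $v$ has value $\bot$. Otherwise all copies of $v$ agree, by the second property, and we let $\hat x(v)$ be their value. By the first property, $\hat x$ is valid. Its cost is at most the optimum of $\Jc$.

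Now take any valid $x$. Give each portal $p$ the value $x(z(p))$. Give a copy of $v$ the value $\bot$ if $x$ deletes $v$ or a vertex on the path of one of its links, and the value $x(v)$ otherwise. This satisfies all constraints of $\Jc$ and costs at most $w'(x)$.
\end{proof}

So we want split instances of small treewidth whose load is close to $w$. Here the treewidth is that of the graph on the variables whose edges are the constraints. We achieve this on average with respect to any given lengths.

\begin{proposition}\label{prop:split}
Let $\eta\in(0,1/2]$. Let $\ell_v>0$ be lengths with $w_v\ell_v\ge M_0/(2n)$ for all $v$, where $M_0=\sum_vw_v\ell_v$. One can construct a split instance with polynomially many variables, together with a tree decomposition of width $O(\eta^{-1}\log n)$, such that
\[
\sum_vw'_v\ell_v\le(1+\eta)M_0 .
\]
The expected time is $n^{O(1/\eta)}$ times a polynomial in the input length.
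\end{proposition}

\subsection{Proof Overview}\label{sec:over2}

Think of $\ell_v$ as the probability that the optimal solution deletes $v$. Then the label of a portal predicts the label of a vertex at distance $\delta$, except with probability $\delta$. To split the instance along a separator, we duplicate each separator vertex $v$ and link its copies to a nearby portal. This costs about $w_v(\ell_v+\delta)$.

In a square grid with uniform weights and lengths, we would place $m$ portals along the middle column and pay an $O(1/m)$ fraction of $M_0$. The recursion has depth $O(\log n)$, so we could take $m=O(\eta^{-1}\log n)$. We show that the same tradeoff holds in every minor free graph, with arbitrary weights and lengths.

There are two difficulties. The first is that a ball may contain an unbounded number of well separated vertices, so a cheap separator need not be close to few portals. We handle this by partitioning the graph into connected sets, each of which is cheap and needs $O(1)$ portals, such that the quotient graph has a vertex cover of size $O(m^2)$. Theorem~\ref{thm:grid} then gives a separator made of $O(m)$ of these sets.

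The second difficulty is that old portals must be forgotten, since otherwise the width would be $m\log n$. For this we attach to each portal a connected set, its hull, which contains the vertices linked to it. A later separator meets only $O(m)$ hulls, and each of the other portals is needed on one side only.

\subsection{Algorithm}

\noindent\begin{boxedminipage}{\textwidth}
\begin{algo}[Approximation scheme]\label{alg:mwu}
Set $Q_v=1$ for all $v$. Repeat the following steps $\tau=\lceil n\log_2n/\eta\rceil$ times, and return the cheapest labeling found.
\begin{enumerate}
\item Let $q_v=Q_v/\sum_yQ_y$ and $\ell_v=(q_v+1/n)/w_v$.
\item Construct a split instance by Proposition~\ref{prop:split}, and let $w'$ be its load.
\item Solve it exactly by dynamic programming, and obtain a labeling by Lemma~\ref{lem:load}.
\item Let $g_v=w'_v/w_v-1$, and multiply $Q_v$ by $1+g_v/n$.
\end{enumerate}
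\end{algo}
\end{boxedminipage}

\subsection{Main Lemma}

We build the split instance recursively. Fix the lengths $\ell$. The \emph{length} $\lambda$ of a copy of $v$ is $\ell_v$ plus the sum, over its links $(p,W)$, of $\sum_{y\in W}\ell_y$. Its \emph{mass} is $w_v\lambda$. The total mass of all copies equals $\sum_vw'_v\ell_v$.

\begin{definition}[Piece]
A \emph{piece} consists of the following data.
\begin{itemize}
\item A subgraph $H$ of $G$, with one copy of each of its vertices. We write $\lambda_v$ for the length of this copy of $v$.
\item A set $X\subseteq V(H)$ of \emph{shared} vertices.
\item A set of \emph{permanent} portals and a set of \emph{live} portals. Each live portal has a \emph{hull}, and the hulls are disjoint connected subsets of $V(G)$.
\end{itemize}
We require that every link of an unshared vertex $v$ uses a portal of the piece, and that $v$ has a link to a live portal exactly when $v$ lies in its hull.

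An unshared vertex is \emph{tied} if it lies in a hull, and \emph{free} otherwise. The \emph{mass} of the piece is $M=\sum_{v\in V(H)\setminus X}w_v\lambda_v$. Its \emph{size} $t$ is $|X|$ plus the number of live portals.
\end{definition}

A \emph{split} of a piece introduces some new portals, declares some more vertices shared, and produces child pieces, subject to the following rules.
\begin{itemize}
\item The graphs of the children are subgraphs of $H$ whose union is $H$.
\item A shared vertex keeps its copy, and this copy is shared in every child that contains the vertex.
\item The copy of any other vertex is replaced by one unshared copy for each child containing the vertex, and possibly one \emph{spare} copy that belongs to no child. These copies inherit all the old links and may get new ones. They must be connected by common links.
\item The children and the spare copies use only portals of the piece and new portals.
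\end{itemize}

\begin{lemma}\label{lem:split}
There is a constant $C_0=C_0(r)\ge1$ such that the following holds for all $m\ge C_0$. Every piece of mass $M>0$ and size $t\le m^2$ has a split with at most $C_0m$ new portals, at most $C_0m$ newly shared vertices and at most $C_0m$ children, such that:
\begin{enumerate}
\item the total mass of all copies increases by at most $C_0M/m$;
\item every child has mass at most $2M/3$;
\item every child either has size at most $t/2+C_0m$ and no new permanent portal, or has size at most $t+C_0$ and at most $C_0$ new permanent portals.
\end{enumerate}
The split can be found in expected time $2^{O(m)}$ times a polynomial.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:ptas}}

We first prove Proposition~\ref{prop:split}. Let $h=\lceil\log_{3/2}(2n)\rceil+1$ and $m=\lceil3C_0h/\eta\rceil$. Start from the piece $H=G$, with no links, shared vertices or portals. Apply Lemma~\ref{lem:split} to every piece of positive mass.

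Every copy has mass at least $M_0/(2n)$, so the recursion has depth at most $h$. By induction, a piece at depth $j$ has size at most $2C_0m+C_0j\le m^2$, so the lemma always applies. It also has at most $C_0j$ permanent portals. Each level multiplies the total mass by at most $1+C_0/m$. Hence the final total mass is at most $e^{\eta/3}M_0\le(1+\eta)M_0$. In particular there are at most $4n$ copies at any time, and there are $O(nmh)$ pieces.

In a leaf of the recursion all vertices are shared, and we impose the edges of its graph on their copies. Every edge of $G$ lies in some leaf. The copies of a vertex stay connected by common links, because links are inherited. So we obtain a split instance.

The tree decomposition follows the recursion. The bag of a piece contains its shared copies and its portals, together with the portals and shared copies introduced by its split. Each spare copy gets a pendant bag, consisting of itself and the bag of the piece that created it. A variable is introduced at one node and is only passed from parents to children, so it appears in a connected subtree. Each edge constraint lies in a leaf bag. Each link lies in the bag where its copy becomes shared, or in the bag of its spare copy. All bags have size $O(m)$. This proves Proposition~\ref{prop:split}.

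Now consider Algorithm~\ref{alg:mwu}. In step 1 we have $M_0=2$ and $w_v\ell_v\ge1/n$, so Proposition~\ref{prop:split} applies. It gives
\[
g_v\ge0\qquad\text{and}\qquad\sum_v(q_v+1/n)\,g_v\le2\eta .
\]
Thus $g_v\le n$, and $\sum_vQ_v$ grows by a factor of at most $1+2\eta/n$ in each iteration. Let $\bar g_v$ be the average of $g_v$ over the iterations. Since $1+y\ge2^y$ on $[0,1]$, at the end we have
\[
2^{\tau\bar g_v/n}\le Q_v\le n\,e^{2\eta\tau/n},
\]
and so $\bar g_v\le4\eta$ for every $v$. The average load is therefore at most $(1+4\eta)w$ in every coordinate. By Lemma~\ref{lem:load}, applied with an optimal $x$, the average cost of the labelings found is at most $(1+4\eta)\OPT$. Each dynamic program has $(k+1)^{O(m)}=n^{O(\eta^{-1}\log k)}$ states per bag. Replacing $\eta$ by $\eta/4$ completes the proof. \qed

\section{Splitting a Piece}\label{sec:split}

We now prove Lemma~\ref{lem:split}. Let $G^+$ be the union of $H$ and the subgraphs of $G$ induced by the hulls. It is a subgraph of $G$, and all neighborhoods below are taken in $G^+$. We measure mass in units of $\sigma=M/m^2$, and define
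\[
\mu_v=\begin{cases}\min\{1,\,w_v\lambda_v/\sigma\}&\text{if }v\in V(H)\setminus X,\\ 1&\text{if }v\in X,\\ 0&\text{if }v\in V(G^+)\setminus V(H).\end{cases}
\]
Then $\mu(V(G^+))\le2m^2$. Let $F$ be the subgraph of $H$ induced by the free vertices, and give each edge $uv$ of $F$ the length $\max\{\lambda_u,\lambda_v\}$. Distances and balls refer to $F$.

\subsection{Clusters and Territories}

Call a ball $A$ \emph{big} if $\mu(N[A])\ge\kappa$. For each free vertex that has a big ball around it, consider the smallest such ball. Go through these balls by increasing radius, and select each one that is disjoint from those already selected.

Let $Z$ consist of the centers of the selected balls and of all free vertices with $\mu_v=1$. We call its elements \emph{centers}. By Lemma~\ref{lem:density}, $|Z|=O(m^2)$. Let $\delta(v)=d(v,Z)$, which is infinite in components of $F$ that have no center. If $B(v,R)$ is big, then it meets a selected ball of radius at most $R$, so $\delta(v)\le2R$. Hence
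\begin{equation}\label{eq:small}
\mu(N[B(v,R)])<\kappa\qquad\text{whenever }R<\delta(v)/2.
\end{equation}

Given a set $Y$ of free vertices, we call the components of $F-Y$ \emph{clusters}, and we define
\[
c_v=\min\{1,\,w_v(\lambda_v+\delta(v))/\sigma\}\ \text{ for }v\in Y,\qquad c_v=\mu_v\ \text{ for }v\in V(G^+)\setminus Y .
\]

\begin{lemma}\label{lem:clusters}
One can find a set $Y$ with $Z\subseteq Y\subseteq\{v:\delta(v)<\infty\}$, and a partition of $\{v:\delta(v)<\infty\}$ into connected \emph{territories} $T_z\ni z$, one for each $z\in Z$, such that:
\begin{enumerate}
\item $c(V(G^+))=O(m^2)$, and $c(N[C])=O(1)$ for every cluster $C$;
\item every cluster lies in one territory, or is a component of $F$ with no center;
\item if $v$ lies in $T_z$, or is a free neighbor of a cluster in $T_z$, then $d(z,v)=O(\delta(v)+\lambda_v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A component of $F$ with no center is a cluster, and it satisfies the first property by~\eqref{eq:small}. We ignore these components from now on.

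\emph{The set $Y$.} For $i\in\mathbb Z$, let $R_i=1.001^i$ and $V_i=\{v:R_i<\delta(v)\le R_{i+1}\}$. For each nonempty $V_i$, apply Theorem~\ref{thm:cover} to $F$ with $\Delta=R_i/20$. Let $\mathcal A_i$ be the collection of sets in the $s$ partitions that meet $V_i$. Every vertex in a set of $\mathcal A_i$ has $\delta\in[0.95R_i,1.06R_i]$. So each vertex lies in $O(1)$ sets, over all $i$.

For $A\in\mathcal A_i$, let $f_A(v)=d(v,V(F)\setminus A)$. For a threshold $\theta_A\in[R_i/1000,\,R_i/500]$, define the \emph{core} and the \emph{rim} of $A$ by
\[
A^\circ=\{v:f_A(v)>\theta_A\},\qquad\operatorname{rim}(A)=\{v\in A:|f_A(v)-\theta_A|\le\lambda_v\}.
\]
For a uniformly random threshold, a vertex $v\in A$ is in the rim with probability at most $\min\{1,2000\lambda_v/R_i\}$. This probability times $\min\{1,w_v(\lambda_v+\delta(v))/\sigma\}$ is $O(\mu_v)$. So we can choose $\theta_A$ such that $c(\operatorname{rim}(A))=O(\mu(A))$ when the rim is put in $Y$.

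Call $v$ \emph{long} if $\lambda_v\ge\delta(v)/2000$. Centers are long. Let $Y$ consist of all long vertices and all rims. Long vertices have $c_v=O(\mu_v)$, and so $c(V(G^+))=O(m^2)$.

\emph{Two facts about cores.} First, every edge of $F$ leaving a core $A^\circ$ has an endpoint in $Y$. Indeed, let $A\in\mathcal A_i$ and let $y$ be the endpoint of larger length. Then $|f_A(y)-\theta_A|\le\lambda_y$. If $y\in A$, then $y$ is in the rim. Otherwise $f_A(y)=0$, so $\lambda_y\ge R_i/1000$. Then $\delta(y)\le1.06R_i+\lambda_y\le2000\lambda_y$, and $y$ is long. It follows that every cluster is either contained in $A^\circ$ or disjoint from it.

Second, for each $v\in V_i$ some $A\in\mathcal A_i$ contains $B(v,R_i/180)$. Since $1/180-1/1000>1/500$, this set satisfies
\begin{equation}\label{eq:core}
B(v,R_i/1000)\subseteq A^\circ .
\end{equation}

\emph{The cost of a cluster.} Let $C$ be a cluster and $v\in C$. By the two facts, $C$ has diameter at most $\delta(v)/20$. So $\mu(N[C])<\kappa$ by~\eqref{eq:small}. This accounts for all vertices of $N[C]$ that are long or lie outside $Y$, as they have $c=O(\mu)$.

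Any other vertex $y\in N[C]$ lies in the rim of some set $A$. Neither $y$ nor its neighbor in $C$ is long, so $d(v,y)\le0.06\,\delta(v)$. The set $A$ has diameter at most $\delta(y)/19$, so $A\subseteq B(v,\delta(v)/5)$. The rims of all such sets together cost $O(\mu(B(v,\delta(v)/5)))$, which is $O(1)$ by~\eqref{eq:small}. This proves the first property.

\emph{The territories.} Start with $T_z=\{z\}$, and call the vertices in the territories assigned. Process the nonempty $V_i$ in increasing order of $i$. Round $i$ has $s$ steps, one for each partition. In a step, consider each $A\in\mathcal A_i$ from this partition, and each component of the unassigned part of $F[A^\circ]$. If the component is joined to a previously assigned vertex by an edge of length at most $2R_i$, add it to the territory of one such vertex. The territories stay connected, and no cluster is ever divided.

We claim that all of $V_i$ is assigned after round $i$. Let $v\in V_i$, and consider the step for a set $A$ satisfying~\eqref{eq:core}. If $v$ is still unassigned, follow a shortest path from $v$ towards $Z$ up to the first assigned vertex. By induction, the vertices before it have $\delta>R_i$. So they are within distance $R_i/1000$ of $v$, and they lie in $A^\circ$. The last edge has length at most $\delta(v)\le2R_i$. Hence $v$ is assigned in this step. This proves the claim and the second property.

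A step of round $i$ increases the largest distance from an assigned vertex to its center by at most $3R_i$. So a vertex $v$ added to $T_z$ in round $i$ satisfies
\[
d(z,v)\le3s\sum_{j\le i}R_j=O(R_i)=O(\delta(v)).
\]
Finally, let $y$ be a free neighbor of a vertex $v$ in a cluster. Since $v$ is not long, $d(v,y)\le\lambda_y+\delta(v)/2000$. Hence $\delta(v)\le2(\delta(y)+\lambda_y)$, and the third property holds for $y$ too.
\end{proof}

\subsection{A Cheap Separator}

A \emph{singleton} is a vertex of $G^+$ that lies in no cluster. The clusters and the singletons are the \emph{atoms}. Every neighbor of a cluster is a singleton that belongs to $H$.

The \emph{price} of a union $U$ of atoms is the $c$-weight of the set consisting of $U$ and the neighbors of the clusters in $U$. The price is monotone and subadditive, and it is at most $c(N[U])$. By Lemma~\ref{lem:clusters}, every atom has price $O(1)$.

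The \emph{color classes} are the territories, the hulls, and the sets $\{v\}$ for the shared vertices $v$ outside the hulls. They are disjoint connected unions of atoms, and there are $O(m^2)$ of them. The only uncolored atoms are the components of $F$ with no center.

We balance a measure $\nu$ of total weight at most $2$. It gives weight $w_v\lambda_v/M$ to each unshared vertex of $H$ and weight $1/t$ to each shared vertex. It gives an additional weight $1/t$ to one vertex of each hull.

\begin{lemma}\label{lem:sep}
One can partition $V(G^+)$ into unions of atoms $S,U_1,\dots,U_9$, some possibly empty, such that:
\begin{enumerate}
\item there is no edge between different $U_i$, and $\nu(U_i)\le1/2$ for all $i$;
\item $S$ is partitioned into $O(m)$ \emph{parts}, each a union of atoms of price $O(1)$;
\item the colored atoms in $S$ are partitioned into $O(m)$ \emph{patches}, each connected and contained in one color class, and each part meets $O(1)$ patches.
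\end{enumerate}
\end{lemma}
\begin{proof}
In each color class, choose a maximal family of disjoint sets, each minimal among the connected unions of atoms with price at least $\kappa$. If there is no such set, choose the whole class. Call the chosen sets \emph{anchors}. By minimality, an anchor has price $O(1)$. By Lemma~\ref{lem:density}, there are $O(m^2)$ anchors.

Call the components that remain in a color class after removing its anchors \emph{legs}. By maximality, a leg has price less than $\kappa$. It is adjacent to an anchor of its own class, and we fix one such anchor as its \emph{root}. We also regard each uncolored atom as a leg without a root. Its price is less than $\kappa$ by~\eqref{eq:small}.

Next, choose a maximal family of disjoint sets, each minimal among the connected unions of legs that have price at least $\kappa$ or have at least $\kappa$ distinct roots. Call them \emph{bundles}. A bundle has price less than $2\kappa$ and at most $\kappa$ roots. By Lemma~\ref{lem:density}, there are $O(m^2)$ bundles of price at least $\kappa$. There are also $O(m^2)$ bundles with $\kappa$ roots. To see this, contract the anchors, and apply Lemma~\ref{lem:density} with weight one on the anchors and weight zero elsewhere.

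The components of $G^+$ that remain after removing all anchors and bundles are unions of legs. By maximality, each has price less than $\kappa$ and fewer than $\kappa$ roots. Call the anchors, the bundles and these components \emph{parts}.

Contracting the parts gives a minor of $G$, in which the anchors and the bundles form a vertex cover of size $O(m^2)$. By Theorem~\ref{thm:grid}, this minor has treewidth $O(m)$. A tree decomposition of width $O(m)$ can be found in time $2^{O(m)}\operatorname{poly}(n)$~\cite{Korhonen}.

Root the decomposition. Repeatedly take a deepest node whose subtree still carries $\nu$-weight more than $1/4$, select its bag, and discard the vertices appearing in that subtree. This selects at most eight bags, and their removal leaves components of weight at most $1/4$. Let $S$ be the union of the parts in these bags and of the roots of the legs in these parts. Then $S$ consists of $O(m)$ parts. Grouping the components of $G^+-S$ greedily gives $U_1,\dots,U_9$.

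For each anchor in $S$, form a patch from the anchor and all legs in $S$ rooted at it. Each patch is connected and lies in one color class, and each part meets at most $\kappa$ patches.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:split}}

Let $\partial$ be the set of vertices of $H$ that are singletons in $S$ or neighbors of clusters in $S$. Then $c(\partial)=O(m)$.

\paragraph{New shared vertices.}
Declare every vertex $v\in\partial$ with $c_v=1$ shared. There are $O(m)$ such vertices, and they include the previously shared vertices of $\partial$. Call the other vertices of $\partial$ \emph{cheap}. A cheap vertex has $w_v\lambda_v\le c_v\sigma$. If it is free, then it lies in $Y$, and $w_v(\lambda_v+\delta(v))=c_v\sigma$.

\paragraph{New portals.}
For each patch contained in a territory $T_z$, create a portal $p$ with $z(p)=z$. Its hull is initially the patch. Each free vertex of $\partial\setminus S$ is adjacent to a cluster in one of these patches, and we add it to the hull of one such patch. The new hulls are connected and disjoint. They consist of free vertices, so they avoid the old hulls. Every free vertex of $\partial$ lies in exactly one of them.

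\paragraph{Children.}
There are two kinds of children, and each is an induced subgraph of $H$.
\begin{itemize}
\item For $i=1,\dots,9$, the \emph{side} $i$ consists of the vertices of $H$ that lie in $U_i$ or are singletons in $S$. Its live portals are the new portals and the old live portals whose hulls meet $U_i\cup S$. Its permanent portals are the old ones.
\item For each part $P\subseteq S$, the \emph{inner child} of $P$ consists of the clusters in $P$ and their neighbors. Its live portals are the old live portals. Its permanent portals are the old ones, together with the $O(1)$ new portals whose patches meet $P$.
\end{itemize}
An edge of $H$ incident to a cluster in $S$ lies in an inner child, and every other edge lies in a side. Every vertex of $H$ lies in some child, and only vertices of $\partial$ lie in more than one.

\paragraph{Links.}
All copies inherit the old links. The copies of a cheap tied vertex therefore have a common link already, and we add nothing to them.

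Let $v$ be cheap and free. We link its copies in the sides to the new portal whose hull contains $v$. In an inner child, $v$ is adjacent to some cluster of that child, and we link its copy to the portal of the patch containing this cluster. Each of these links uses a shortest path in $F$ from $z(p)$ to $v$. We also create a spare copy of $v$ that has all these links. It connects the copies of $v$.

The children are pieces. In a side, an unshared vertex lies in a new hull exactly when it is cheap and was free, and then it has the required link. An unshared vertex that was tied keeps its link, and its portal remains live. In an inner child, the hulls are the old ones, and all new links use permanent portals.

\paragraph{Mass.}
Let $(p,W)$ be a new link of $v$. Charging each vertex of $W$ other than $v$ to the next edge gives
\[
\sum_{y\in W}\ell_y\le d(z(p),v)+\lambda_v=O(\delta(v)+\lambda_v),
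\]
by Lemma~\ref{lem:clusters}. So the link adds mass $O(c_v\sigma)$.

Suppose that a cheap vertex $v$ lies in $j_v$ inner children. Then it has $O(1+j_v)$ copies, with $O(1+j_v)$ new links in total. So all copies of cheap vertices together have mass
\[
O\Big(\sigma\sum_{v\text{ cheap}}(1+j_v)\,c_v\Big)=O\Big(\sigma\sum_{\text{parts }P\subseteq S}\operatorname{price}(P)\Big)=O(\sigma m)=O(M/m).
\]
No other vertex changes its mass. This proves the first property.

Since $\nu(U_i)\le1/2$, a side has mass at most $M/2+O(M/m)$. A vertex $v$ in a cluster is not a center, so its mass is exactly $c_v\sigma$. Hence the inner child of $P$ has mass $O(\sigma\cdot\operatorname{price}(P))=O(M/m^2)$. Both bounds are at most $2M/3$ when $m\ge C_0$ and $C_0$ is large enough. This proves the second property.

\paragraph{Size.}
An old hull that meets $S$ contains a patch, so there are $O(m)$ such hulls. An old hull that meets $U_i$ but not $S$ is connected, so it lies inside $U_i$. Since $\nu(U_i)\le1/2$, the number of these hulls plus the number of previously shared vertices in $U_i$ is at most $t/2$. Side $i$ has only $O(m)$ other shared vertices and $O(m)$ new portals. So its size is at most $t/2+O(m)$.

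The inner child of $P$ has at most $t$ live portals. Each of its shared vertices contributes one to the price of $P$, so it has $O(1)$ shared vertices. It has $O(1)$ new permanent portals. This proves the third property.

All steps other than computing the tree decomposition take expected polynomial time. \qed

\section{Discussions and Open Problems}

The main question left open is whether $\MUG_k$ has an approximation scheme in minor free graphs whose running time is polynomial in both $n$ and $k$. We do not know this even for planar graphs. Theorem~\ref{thm:const} conditions on one label at a time, while Theorem~\ref{thm:ptas} remembers $O(\log n)$ labels at a time. It would already be interesting to achieve a ratio independent of $r$ in time $(nk)^{f(r)}$.

A second question concerns algorithms whose running time is polynomial in $r$ as well. The hardness result announced in~\cite{OAI2} implies that their ratio must grow with $r$, unless $\mathbf{NP}\subseteq\mathbf{BPP}$. We do not know the right rate of growth for unbounded alphabets.

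Finally, our links use the fact that a label determines the next label in both directions of an edge. Does a similar approximation scheme exist for implication constraints, as in {\sf Min-2SAT-Deletion}?

\end{document}
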